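\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,urlcolor=black,linkcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[thm]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\mid}{\mathrel{|}\allowbreak}
\renewcommand{\restriction}{\mathbin\upharpoonright}

\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\add}{Add}
\DeclareMathOperator{\supp}{supp}

\newcommand\s{\subseteq}
\newcommand\conc[1]{{}^\smallfrown\langle #1\rangle}
\newcommand\lex{<_{\mathrm{lex}}}
\def\br{\blacktriangleright}

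\title{A basis theorem for higher Aronszajn lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
It is equiconsistent with a weakly compact cardinal that some $\aleph_2$-Aronszajn line embeds into all the others.
More generally, at successors of regulars, at successors of singulars and at inaccessibles,
the least size of a basis for the Aronszajn lines can be any prescribed positive integer.
In the inaccessible case, all $C$-sequences are trivial and the linear orders of size $\kappa$ admit a finite basis, although $\kappa$ is not weakly compact.
The models are built by equipping Kunen's tree with generic self-embeddings.
\end{abstract}
\maketitle

\section{Introduction}
A \emph{basis} for a class of linear orders is a subclass $\mathcal B$ such that every order in the class contains a copy of a member of $\mathcal B$.
By a classical characterization, an uncountable cardinal $\kappa$ is weakly compact iff $\kappa$ and its reverse $\kappa^*$ form a basis for the linear orders of size $\kappa$.
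At the first uncountable cardinal, Moore \cite{Moore} proved that the Proper Forcing Axiom yields a five-element basis.
The heart of his theorem is that a Countryman line and its reverse then form a basis for the $\aleph_1$-Aronszajn lines.\footnote{Aronszajn lines and the other notions used in our results are defined in Section~\ref{prelim}.}
Two is optimal here, since Countryman lines exist \cite{Shelah} and no uncountable order embeds into both such a line and its reverse.

Is there a basis theorem for the $\kappa$-Aronszajn lines when $\kappa>\aleph_1$, other than the vacuous one given by the tree property?
Inamdar and Rinot \cite{IR} showed that the direct analog of Moore's theorem is false: if there is an $\aleph_2$-Aronszajn line, then there is one with no $\aleph_2$-Countryman suborder.
They also obtained non-structure theorems at other successors of regulars, at successors of singulars and at inaccessibles.
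The positive results we are aware of concern restricted classes.
Krueger \cite{Krueger}, lifting a theorem of Abraham and Shelah \cite{AS}, proved it consistent that all normal countably closed $\aleph_2$-Aronszajn trees are club-isomorphic.
Cummings, Eisworth and Moore \cite{CEM} constructed in $L$ higher Countryman lines that are minimal, that is, they embed into each of their own suborders of full size.

For an inaccessible $\kappa$, the question asks how close to weak compactness a cardinal can come without attaining it.
One measure of this is the $C$-sequence number $\chi(\kappa)$ of Lambie-Hanson and Rinot \cite{LHR}.
Its least value short of weak compactness is $\chi(\kappa)=1$, which holds in Kunen's model \cite[\S3]{Kunen} and in the model of Rinot, You and Yuan \cite{RYY}.
In both, weak compactness fails on account of a $\kappa$-Souslin tree.
Here we build models of $\chi(\kappa)=1$ in which the counterexamples to weak compactness among linear orders reduce to finitely many.
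The method applies to accessible cardinals as well, and it answers the above question in the affirmative.

\begin{mainthm}
Suppose that $\kappa$ is a regular uncountable cardinal and that $\add(\kappa,1)$ forces the tree property at $\kappa$.
For every positive integer $n$, there is a ${<}\kappa$-distributive forcing extension in which all of the following hold:
\begin{enumerate}[label=(\arabic*)]
\item there are $\kappa$-Aronszajn lines, and the least size of a basis for them is $n$;
\item some $\kappa$-Aronszajn tree club-embeds into every $\kappa$-Aronszajn tree;
\item if $\kappa$ is strongly inaccessible, then $\chi(\kappa)=1$ and the least size of a basis for the linear orders of size $\kappa$ is $n+2$.
\end{enumerate}
\end{mainthm}

The hypothesis is known to be consistent at an inaccessible, at $\aleph_2$, and at the successor of a singular cardinal.
In particular, a single $\aleph_2$-Aronszajn line may embed into all the others, which is impossible at $\aleph_1$.
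Likewise, the linear orders of size $\kappa$ may have a three-element basis for an inaccessible $\kappa$ that is not weakly compact.
We shall see that each of these two statements is equiconsistent with a weakly compact cardinal.

To explain the approach, consider Kunen's model. It contains a $\kappa$-Souslin tree $T$ such that forcing with $T$ adds a branch to every $\kappa$-Aronszajn tree $S$.
A name for this branch gives a monotone map $\pi:T\rightarrow S$, but $\pi$ need not respect the lexicographic orders.
One would like to correct this as in a fusion argument, by recursively building a map $e:T\rightarrow T$ that sends each splitting of $T$ to a splitting on which $\pi$ behaves well.
The successor steps are easy. At a limit step, however, the image of a chain may have no upper bound in $T$, and we cannot ask for $T$ to be closed, as it has to be Aronszajn.

Our solution is to add all such maps $e$ generically, and to analyze the iteration together with one generic branch $d$ through $T$.
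A limit level of $T$ can then be taken to be the orbit of an initial segment of $d$ under the maps that are being added.
The orbit is large enough for all recursions to continue, so that the whole process is ${<}\kappa$-closed and $T$ keeps forcing the tree property.
It is also small enough for every branch of $T$ in the extension to lie in the orbit of $d$.
This rigidity shows that $T$ is Aronszajn, and it lets us count the minimal lines.

Kunen \cite{Kunen} introduced the device of regaining closure by adding a generic branch.
Its use along an iteration is familiar from the work of Cummings, Foreman and Magidor \cite{CFM} on squares and reflection,
and our starting point was the idea of \cite{RYY} to add further structure together with Kunen's tree.

\subsection{Organization of this paper}
Section~\ref{prelim} reviews trees, lines and $C$-sequences, explains why coherent trees must be avoided, and isolates the notion of a \emph{fusion tree}.

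In Section~\ref{forcing}, we force the existence of a fusion tree. The tree property is used only in the last result of that section.

In Section~\ref{basis}, we derive the basis theorems from a fusion tree and prove the main theorem.

\section{Preliminaries}\label{prelim}
Throughout, $\kappa$ denotes a regular uncountable cardinal and $\acc(\kappa)$ is the set of nonzero limit ordinals below it.
The poset $\add(\kappa,1)$ adds one Cohen subset of $\kappa$.
A poset is \emph{${<}\kappa$-distributive} iff it adds no sequences of ordinals of length less than $\kappa$.

\subsection{Trees and lines}
As in \cite{RYY}, all of our trees are streamlined. Thus, a \emph{tree} is a set $T\s{}^{<\kappa}H_\kappa$ closed under initial segments and ordered by inclusion.
We write $T_\alpha:=\{t\in T\mid\dom(t)=\alpha\}$ and $T\restriction\alpha:=\bigcup_{\beta<\alpha}T_\beta$.
It is a \emph{$\kappa$-tree} iff $0<|T_\alpha|<\kappa$ for all $\alpha<\kappa$.
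By a \emph{branch} of $T$, we mean a function with domain $\kappa$ all of whose proper initial segments are in $T$.
A \emph{$\kappa$-Aronszajn tree} is a $\kappa$-tree with no branch, and the \emph{tree property} at $\kappa$ asserts that there are no such trees.
For incomparable sequences $s$ and $t$, $\Delta(s,t)$ is the least ordinal at which they differ.

A tree is \emph{normal} iff each of its nodes has an extension in every higher nonempty level.
For sequences $s,t$, let $s*t$ be the sequence with domain $\dom(t)$ that agrees with $s$ on $\dom(s)\cap\dom(t)$ and with $t$ elsewhere.
A tree is \emph{uniformly homogeneous} iff it is closed under $*$.

A map $f$ between trees is \emph{monotone} iff $s\s t$ implies $f(s)\s f(t)$.
In this case, for a branch $b$ of its domain, we let $\hat f(b):=\bigcup_{\alpha<\kappa}f(b\restriction\alpha)$.

\begin{defn}
A $\kappa$-tree $T$ \emph{club-embeds} into a $\kappa$-tree $S$ iff there are a club $D\s\kappa$ and a level-preserving map $f:\bigcup_{\delta\in D}T_\delta\rightarrow S$
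such that $s\s t$ iff $f(s)\s f(t)$.
\end{defn}

For a linear order $K$, a set $D\s K$ and $x\in K$, the \emph{cut} of $x$ over $D$ is $\{y\in D\mid y<_Kx\}$.

\begin{defn}\label{defline}
A \emph{$\kappa$-Aronszajn line} is a linear order $K$ of size $\kappa$ such that:
\begin{itemize}
\item neither $\kappa$ nor $\kappa^*$ embeds into $K$;
\item for every $D\in[K]^{<\kappa}$, the elements of $K$ have fewer than $\kappa$ many cuts over $D$.\footnote{Equivalently, no suborder of size $\kappa$ has a dense subset of size less than $\kappa$, where a set is dense iff it meets $[x,y]$ whenever $x<y$.}
\end{itemize}
\end{defn}

This class is closed under reversal and under passing to suborders of size $\kappa$.
If $\kappa$ is strongly inaccessible, then the second requirement is automatic.

Given a tree $S$ and a linear ordering $\lhd$ of the values taken by its nodes, let $s<_\lhd t$ iff either $s\subsetneq t$,
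or $s$ and $t$ are incomparable and $s(\Delta(s,t))\lhd t(\Delta(s,t))$.
This is a linear ordering of $S$. We denote it by $\lex$ when $\lhd$ is the usual ordering of the ordinals.
The next two lemmas are standard.

\begin{lemma}\label{treetoline}
If $S$ is a $\kappa$-Aronszajn tree, then $(S,<_\lhd)$ is a $\kappa$-Aronszajn line.
\end{lemma}
\begin{proof}
Given $D\in[S]^{<\kappa}$, fix $\alpha<\kappa$ with $D\s S\restriction\alpha$.
The cut of a node $s$ over $D$ is determined by $s\restriction\alpha$, so there are fewer than $\kappa$ many cuts.

Suppose that $\langle s_i\mid i<\kappa\rangle$ is strictly increasing or strictly decreasing.
For each $\alpha<\kappa$, a tail of $\langle s_i\restriction\alpha\mid i<\kappa\rangle$ is a weakly increasing or weakly decreasing sequence in $S_\alpha$,
so it is eventually constant. The union of the eventual values is a branch of $S$. This is a contradiction.
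\end{proof}

\begin{lemma}\label{linetotree}
For every $\kappa$-Aronszajn line $K$, there are a $\kappa$-Aronszajn tree $S\s{}^{<\kappa}2$ and a map $x:S\rightarrow K$
such that $x(s)<_Kx(t)$ for all incomparable $s\lex t$ in $S$.
\end{lemma}
\begin{proof}
Fix an injective enumeration $\langle k_\beta\mid\beta<\kappa\rangle$ of $K$.
Define $c_\beta:\beta\rightarrow2$ by letting $c_\beta(\alpha):=1$ iff $k_\alpha<_Kk_\beta$,
and set $S:=\{c_\beta\restriction\alpha\mid\alpha\le\beta<\kappa\}$.
The nodes of $S_\alpha$ code cuts over $\{k_\varepsilon\mid\varepsilon<\alpha\}$, so $S$ is a $\kappa$-tree.
For $s\in S$, let $x(s):=k_\beta$ for some $\beta$ with $s\s c_\beta$.
If $s\lex t$ are incomparable, then $x(s)\le_Kk_{\Delta(s,t)}<_Kx(t)$.

Suppose that $b$ is a branch of $S$. For each $\alpha<\kappa$, pick $\beta_\alpha\ge\alpha$ with $b\restriction\alpha\s c_{\beta_\alpha}$.
Find $I\in[\kappa]^\kappa$ on which $\alpha\mapsto b(\beta_\alpha)$ is constant, and such that $\beta_\alpha<\alpha'$ for all $\alpha<\alpha'$ in $I$.
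For such a pair, $k_{\beta_\alpha}<_Kk_{\beta_{\alpha'}}$ iff $b(\beta_\alpha)=1$.
So $\kappa$ or $\kappa^*$ embeds into $K$, which is a contradiction.
\end{proof}

The minimal lines of Moore's theorem may be taken to come from coherent trees,
where a tree $S\s{}^{<\kappa}\kappa$ is \emph{coherent} iff any two nodes on the same level differ in only finitely many places.
The following well-known argument shows that a one-element basis requires all such trees to be absent.

\begin{prop}\label{coherent}
If there is a coherent $\kappa$-Aronszajn tree, then no $\kappa$-Aronszajn line embeds into all $\kappa$-Aronszajn lines.
\end{prop}
\begin{proof}
Let $S$ be such a tree, and suppose that an order of size $\kappa$ embeds into both $(S,\lex)$ and its reverse.
Then we may pick nodes $s_\delta,t_\delta\in S$ of height at least $\delta$, for $\delta<\kappa$,
such that $s_\delta\lex s_{\delta'}$ iff $t_{\delta'}\lex t_\delta$.
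By Fodor's lemma, there are $\varepsilon<\kappa$ and a stationary $Z\s\acc(\kappa)$ such that $s_\delta$ and $t_\delta$ agree on $[\varepsilon,\delta)$ for every $\delta\in Z$,
and the pair $(s_\delta\restriction\varepsilon,t_\delta\restriction\varepsilon)$ is the same for all $\delta\in Z$.
As $S$ has no branch, there are $\delta<\delta'$ in $Z$ with $s_\delta\restriction\delta\nsubseteq s_{\delta'}$.
Then $\Delta(s_\delta,s_{\delta'})=\Delta(t_\delta,t_{\delta'})$ lies in $[\varepsilon,\delta)$, so the two pairs are ordered in the same way. This is a contradiction.
\end{proof}

\subsection{Fans and strategies}\label{fans}
Fix an integer $m\ge2$ and a group $\Gamma$ of permutations of $m$.
The size of our basis is going to be $m!/|\Gamma|$.
A reader interested only in a one-element basis may take $m=2$ and let $\Gamma$ consist of both permutations.

\begin{defn}
A tree $T\s{}^{<\kappa}m$ is \emph{suitable} iff it is normal and uniformly homogeneous, its levels have size less than $\kappa$,
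and $t\conc{i}\in T$ whenever $t\in T_\alpha$, $i<m$ and $T_{\alpha+1}\neq\emptyset$.
\end{defn}

For the rest of this subsection, $T$ is a suitable $\kappa$-tree.

\begin{defn}
A \emph{fan} is a sequence $\langle u_i\mid i<m\rangle$ of nodes of $T$ for which there are $v\in T$ and $g\in\Gamma$ such that $v\conc{g(i)}\s u_i$ for all $i<m$.
The node $v$ is uniquely determined, and we call $\dom(v)$ the \emph{level} of the fan.
The fan is \emph{over} a node $u$ iff $u\s v$.
\end{defn}

\begin{defn}
A \emph{strategy} is a pair $(r,\sigma)$ such that $r\in T$ and $\sigma$ assigns to every $(\alpha,u)\in\kappa\times T$ a fan $\sigma(\alpha,u)$ over $u$.

For $0<\beta\le\kappa$, a map $e:T\restriction\beta\rightarrow T$ \emph{follows} $(r,\sigma)$ iff the following two hold:
\begin{itemize}
\item $e$ is monotone and $r\s e(\emptyset)$;
\item $\sigma(\dom(t),e(t))(i)\s e(t\conc{i})$ whenever $t\conc{i}\in T\restriction\beta$.
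\end{itemize}
\end{defn}
Note that such a map sends proper extensions to proper extensions, and hence $\dom(e(t))\ge\dom(t)$ for all $t$.

\begin{defn}
A monotone map $w:T\rightarrow T$ is \emph{tame} iff for all sufficiently large $\alpha<\kappa$ and every fan $\langle u_i\mid i<m\rangle$ of level $\alpha$,
the sequence $\langle w(u_i)\mid i<m\rangle$ is a fan of level at least $\alpha$.
\end{defn}

\begin{lemma}\label{tame}
The tame maps are closed under composition. They include the map $t\mapsto x*t$ for every $x\in T$, and every $e:T\rightarrow T$ that follows a strategy.
\end{lemma}
\begin{proof}
The first assertion is clear. Let $\langle u_i\mid i<m\rangle$ be a fan, as witnessed by $v$ and $g$.
If $\dom(v)\ge\dom(x)$, then $x*v$ and $g$ witness that $\langle x*u_i\mid i<m\rangle$ is a fan.
If $e$ follows $(r,\sigma)$, and $v'$ and $g'$ witness that $\sigma(\dom(v),e(v))$ is a fan,
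then $e(u_i)\supseteq e(v\conc{g(i)})\supseteq v'\conc{g'(g(i))}$ for all $i<m$.
Here $g'\circ g\in\Gamma$ and $\dom(v')\ge\dom(e(v))\ge\dom(v)$.
\end{proof}

We also view $T$ as a notion of forcing, in which longer nodes are stronger, and we let $\dot d$ name the generic branch.

\begin{defn}\label{deffusion}
A suitable $\kappa$-tree $T$ is a \emph{$\Gamma$-fusion tree} iff all of the following hold:
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} every strategy is followed by some map $e:T\rightarrow T$;
\item\label{F2} $T$ is ${<}\kappa$-distributive and it forces the tree property at $\kappa$;
\item\label{F3} $T$ forces that every branch of $T$ is equal to $\hat w(\dot d)$ for some tame map $w$ from the ground model.
\end{enumerate}
\end{defn}

Clause~\ref{F1} is trivially true of the full tree ${}^{<\kappa}m$.
The point is to have it together with Clause~\ref{F3}, which makes the tree Aronszajn.

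\subsection{$C$-sequences}
A \emph{$C$-sequence} over $\kappa$ is a sequence $\langle C_\beta\mid\beta<\kappa\rangle$ in which each $C_\beta$ is a closed subset of $\beta$ having the same supremum as $\beta$.
It is \emph{trivial} iff there is a $D\in[\kappa]^\kappa$ each of whose proper initial segments is contained in some $C_\beta$.
In the notation of \cite{LHR}, $\chi(\kappa)=1$ says that all $C$-sequences over $\kappa$ are trivial, but $\kappa$ is not weakly compact.

\begin{fact}[Todor\v{c}evi\'c, {\cite[Theorem~1.8]{Tod}}]\label{todfact}
If $\kappa$ is weakly compact and $\langle C_\beta\mid\beta<\kappa\rangle$ is a $C$-sequence, then there is a club $C\s\kappa$
such that for every $\alpha<\kappa$, $C\cap\alpha=C_\beta\cap\alpha$ for some $\beta<\kappa$.
\end{fact}

\section{Kunen's tree with generic self-embeddings}\label{forcing}

In this section, we assume that $\kappa^{<\kappa}=\kappa$ and $2^\kappa=\kappa^+$, and we keep $m$ and $\Gamma$ as in Subsection~\ref{fans}.

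\begin{defn}
$\mathbb S$ consists of all suitable trees of successor height, ordered by end-extension.
We let $\dot T$ name the union of the generic filter.
\end{defn}

\begin{defn}
For a suitable $\kappa$-tree $T$ and a strategy $(r,\sigma)$, the poset $\mathbb Q(T,r,\sigma)$ consists of the empty map
and of all maps $e:T\restriction(\alpha+1)\rightarrow T$, with $\alpha<\kappa$, that follow $(r,\sigma)$. It is ordered by reverse inclusion.
\end{defn}

Let $\langle\mathbb P_\xi\mid\xi\le\kappa^+\rangle$ be an iteration with supports of size less than $\kappa$ that uses $\mathbb S$ at stage $0$,
and $\mathbb Q(\dot T,\dot r_\eta,\dot\sigma_\eta)$ at each nonzero stage $\eta$, where $(\dot r_\eta,\dot\sigma_\eta)$ is a $\mathbb P_\eta$-name for a strategy.
The choice of these names is immaterial until Theorem~\ref{getfusion}.
For a condition $p$, we write $T^p$ for the tree $p(0)$, and $\supp(p)$ for the set of nonzero elements of its support.
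For $\xi<\xi'$, we regard $\mathbb P_\xi$ as a subset of $\mathbb P_{\xi'}$.
We let $\dot e_\eta$ name the union of the generic filter at a nonzero stage $\eta$.

\begin{defn}
Let $0<\xi\le\kappa^+$ and $\gamma<\kappa$. A pair $(p,d)$ with $p\in\mathbb P_\xi$ is \emph{flat of height $\gamma$} iff the following two hold:
\begin{itemize}
\item the top level of $T^p$ is $T^p_\gamma$, and $d$ belongs to it;
\item for every $\eta\in\supp(p)$, $p(\eta)$ is the check name of a map $e^p_\eta:T^p\restriction(\alpha^p_\eta+1)\rightarrow T^p$,
where $\alpha^p_\eta\le\gamma$ and $e^p_\eta[T^p_{\alpha^p_\eta}]\s T^p_\gamma$.
\end{itemize}
We denote the set of all flat pairs by $\mathbb D_\xi$, and view it as a subset of $\mathbb P_\xi*\dot T$.
\end{defn}

\begin{remark}\label{grow}
Suppose that $(q,d')\le(p,d)$ are flat, and that $\eta\in\supp(p)$. Then $e^p_\eta\s e^q_\eta$.
As these maps send proper extensions to proper extensions, $\alpha^p_\eta<\alpha^q_\eta$ iff the height of $(p,d)$ is smaller than that of $(q,d')$.
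\end{remark}

The next lemma is the core of the construction.

\begin{lemma}\label{limit}
Let $0<\xi\le\kappa^+$ and $\tau\in\acc(\kappa)$. Every decreasing sequence $\langle(p_j,d_j)\mid j<\tau\rangle$ in $\mathbb D_\xi$ has a lower bound $(p,d)\in\mathbb D_\xi$
with $\supp(p)=\bigcup_{j<\tau}\supp(p_j)$.

Furthermore, if the heights are strictly increasing, then $(p,d)$ may be chosen so that every node in the top level of $T^p$
is obtained from $d$ by finitely many applications of the following maps:
\begin{itemize}
\item $b\mapsto x*b$, for $x\in\bigcup_{j<\tau}T^{p_j}$;
\item $b\mapsto e^p_\eta(b\restriction\alpha^p_\eta)$, for $\eta\in\supp(p)$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $\gamma_j$ for the height of $(p_j,d_j)$. Set $U:=\bigcup_{j<\tau}T^{p_j}$, $d:=\bigcup_{j<\tau}d_j$ and $a:=\bigcup_{j<\tau}\supp(p_j)$.
For $\eta\in a$, let $f_\eta$ be the union of the maps $e^{p_j}_\eta$ over all $j$ with $\eta\in\supp(p_j)$.

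$\br$ Suppose that the heights are eventually constant. Then so are the trees and, by Remark~\ref{grow}, so are the maps at each $\eta\in a$.
Let $p$ have tree $U$, and the map $f_\eta$ at each $\eta\in a$.
By induction on $\eta\le\xi$, $p\restriction\eta$ is a condition that extends every $p_j\restriction\eta$. So $(p,d)$ is as sought.

$\br$ Otherwise, by passing to a cofinal subsequence, we may assume that the heights are strictly increasing. Let $\delta$ be their supremum,
and let $B$ be the set of all $b:\delta\rightarrow m$ whose proper initial segments are in $U$.
Then $d\in B$. As $U$ is uniformly homogeneous, $x*b\in B$ for all $x\in U$ and $b\in B$.

Let $\eta\in a$. By Remark~\ref{grow}, the domain of $f_\eta$ is $U\restriction\alpha_\eta$ for a limit ordinal $\alpha_\eta\le\delta$.
For $b\in B$, set
$$F_\eta(b):=\bigcup_{\alpha<\alpha_\eta}f_\eta(b\restriction\alpha).$$
By flatness, $f_\eta(b\restriction\alpha^{p_j}_\eta)$ has domain $\gamma_j$ for a tail of $j<\tau$. Therefore $F_\eta(b)\in B$.

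Let $O$ be the closure of $\{d\}$ under the maps $b\mapsto x*b$ for $x\in U$, and the maps $F_\eta$ for $\eta\in a$.
Since $U$ and $a$ have size less than $\kappa$, so does $O$.
Set $T^p:=U\cup O$. This tree is normal, since $x\s x*d\in O$ for all $x\in U$, and it is uniformly homogeneous. So $T^p\in\mathbb S$.

For $\eta\in a$, set $\alpha^p_\eta:=\alpha_\eta$, and extend $f_\eta$ to a map $e^p_\eta$ on $T^p\restriction(\alpha_\eta+1)$ by letting, for $t\in T^p_{\alpha_\eta}$,
$$e^p_\eta(t):=\bigcup_{\alpha<\alpha_\eta}f_\eta(t\restriction\alpha).$$
Any such $t$ is an initial segment of some $b\in O$, and then $e^p_\eta(t)=F_\eta(b)\in O$.
Thus $e^p_\eta$ is a monotone map that sends the top level of its domain into the top level of $T^p$.

This defines $p$. We verify by induction on nonzero $\eta\le\xi$ that $p\restriction\eta$ is a condition that extends every $p_j\restriction\eta$.
The only step to check is from $\eta\in a$ to $\eta+1$.
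The root and each node of successor height in $\dom(e^p_\eta)$ already belong to the domain of some $e^{p_j}_\eta$,
and $p\restriction\eta$ forces that all of the latter maps follow $(\dot r_\eta,\dot\sigma_\eta)$.
So it forces that $e^p_\eta$ does too. Altogether, $(p,d)$ is a flat lower bound of height $\delta$, and its top level $O$ has the required form.
\end{proof}

\begin{lemma}\label{dense}
For all $0<\xi\le\kappa^+$ and $\gamma<\kappa$, the flat pairs of height at least $\gamma$ are dense in $\mathbb P_\xi*\dot T$.
\end{lemma}
\begin{proof}
A tree in $\mathbb S$ may be extended by one level, by adding all immediate successors of its top nodes.
Using Lemma~\ref{limit} for $\mathbb D_1$ at limit steps, it may therefore be extended to any height below $\kappa$.
Consequently, it suffices to find a flat extension of a given pair $(p,\check x)$ in which $p\in\mathbb P_\xi$ and $x\in T^p$.
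We do so by induction on $\xi$.

$\br$ If $\xi=1$, then extend $x$ to a node in the top level of $T^p$.

$\br$ Suppose that $\xi=\eta+1$ with $\eta>0$. By the induction hypothesis and Lemma~\ref{limit}, $\mathbb P_\eta*\dot T$ has a ${<}\kappa$-closed dense subset,
so $\mathbb P_\eta$ is ${<}\kappa$-distributive.
We may assume that $p\restriction\eta$ forces $p(\eta)$ to be nonempty.
Find $q\le p\restriction\eta$ that decides $p(\eta)$ to be some map $e:T^q\restriction(\alpha+1)\rightarrow T^q$,
and that decides, for every $t\in T^q_\alpha$, the fan $\dot\sigma_\eta(\alpha,e(t))$ to be some sequence $\langle u_{t,i}\mid i<m\rangle$ of nodes of $T^q$.
By the induction hypothesis, $(q,\check x)$ has an extension $(q',d)\in\mathbb D_\eta$.
Extend $e$ to a map $e'$ on $T^{q'}\restriction(\alpha+2)$ by letting $e'(t\conc{i})$ be an extension of $u_{t,i}$ in the top level of $T^{q'}$.
Appending $e'$ to $q'$ at coordinate $\eta$ gives a flat extension of $(p,\check x)$.

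$\br$ If $\cf(\xi)\ge\kappa$, then $p\in\mathbb P_\eta$ for some nonzero $\eta<\xi$, and $\mathbb D_\eta\s\mathbb D_\xi$.

$\br$ Suppose that $\xi$ is a limit ordinal of cofinality $\tau<\kappa$.
Fix a strictly increasing continuous sequence $\langle\xi_j\mid j\le\tau\rangle$ with $\xi_0=1$ and $\xi_\tau=\xi$.
We recursively choose a decreasing sequence of pairs $(q_j,d_j)\in\mathbb D_{\xi_j}$ that extend $(p\restriction\xi_j,\check x)$.
The first is given by the case $\xi=1$.
At a step $j+1$, apply the induction hypothesis to $(q_j{}^\smallfrown(p\restriction[\xi_j,\xi_{j+1})),\check d_j)$.
At a limit step $j$, take the lower bound given by Lemma~\ref{limit}; it extends $(p\restriction\xi_j,\check x)$ by continuity.
Then $(q_\tau,d_\tau)$ is as sought.
\end{proof}

\begin{cor}\label{basic}
\begin{enumerate}[label=(\arabic*)]
\item $\mathbb P_{\kappa^+}*\dot T$ is ${<}\kappa$-distributive;
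\item for every nonzero $\xi<\kappa^+$, $\mathbb P_\xi$ has a dense subset of size $\kappa$, and $\mathbb P_\xi*\dot T$ is forcing equivalent to $\add(\kappa,1)$;
\item $\mathbb P_{\kappa^+}$ has the $\kappa^+$-cc;
\item $\mathbb P_{\kappa^+}$ forces that $\dot T$ is a suitable $\kappa$-tree, and that each $\dot e_\eta$ is a map from $\dot T$ to $\dot T$ that follows $(\dot r_\eta,\dot\sigma_\eta)$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) By Lemmas \ref{limit} and \ref{dense}.

(2) As $\kappa^{<\kappa}=\kappa$, the dense set $\mathbb D_\xi$ has size $\kappa$, and its first coordinates are dense in $\mathbb P_\xi$.
It is ${<}\kappa$-closed, and each of its elements has two incompatible extensions.
It is a standard fact that any such poset is forcing equivalent to $\add(\kappa,1)$.

(3) Given $\kappa^+$ many conditions, we may assume that they are first coordinates of flat pairs.
By the $\Delta$-system lemma, two of them have the same tree and the same maps on their common support.
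Taking the union of their nontrivial coordinates gives a common extension.

(4) The first part follows from Clause~(1) and Lemma~\ref{dense}.
Let $0<\eta<\kappa^+$ and $\alpha<\kappa$. The flat pairs $(p,d)$ with $\eta\in\supp(p)$ are dense.
Below any of them, Lemmas \ref{limit} and \ref{dense} provide a decreasing sequence of flat pairs of length $\alpha+1$ with strictly increasing heights.
By Remark~\ref{grow}, its last element $(q,d')$ satisfies $\alpha^q_\eta\ge\alpha$.
\end{proof}

We now use the second part of Lemma~\ref{limit} to determine all branches of the tree.

\begin{lemma}\label{rigid}
Suppose that $G$ is $\mathbb P_{\kappa^+}$-generic over $V$, that $T:=\dot T^G$, and that $d$ is a generic branch of $T$ over $V[G]$.
Then every branch of $T$ in $V[G][d]$ is equal to $\hat w(d)$ for some tame $w\in V[G]$.
\end{lemma}
\begin{proof}
Work in $V$. For a flat pair $(p,d')$, let $W(p)$ be the set of canonical names for finite compositions of the maps $t\mapsto x*t$ for $x\in T^p$,
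and the maps $\dot e_\eta$ for $\eta\in\supp(p)$. We include the empty composition.
Then $|W(p)|<\kappa$. By Lemma~\ref{tame} and Corollary~\ref{basic}(4), $p$ forces that each member of $W(p)$ is a tame map lying in $V[G]$.

Towards a contradiction, suppose that a flat pair $(p_0,d_0)$ forces that $\dot b$ is a branch which is not of the stated form.
Recursively choose a decreasing sequence of flat pairs $\langle(p_j,d_j)\mid j<\omega\rangle$, of strictly increasing heights $\gamma_j$, such that for all $j<\omega$ and $w\in W(p_j)$,
\begin{equation}\label{differ}
(p_{j+1},d_{j+1})\Vdash\dot b\restriction\gamma_{j+1}\neq\hat w(\dot d)\restriction\gamma_{j+1}.
\end{equation}
To do so, use Corollary~\ref{basic}(1) to decide $\Delta(\dot b,\hat w(\dot d))$ for all $w\in W(p_j)$ at once,
and then use Lemma~\ref{dense} to pass to a flat pair whose height exceeds $\gamma_j$ and all of these ordinals.

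Let $(p,d_\omega)$ be the lower bound given by the second part of Lemma~\ref{limit}, and let $\delta$ be its height.

\begin{claim}
For every $y\in T^p_\delta$, there is a $w\in\bigcup_{j<\omega}W(p_j)$ such that $(p,d_\omega)\Vdash y\s\hat w(\dot d)$.
\end{claim}
\begin{proof}
We induct on the number of steps needed to obtain $y$ from $d_\omega$. For $y=d_\omega$, take the identity.
Suppose that $w$ works for $y$. For $x\in\bigcup_{j<\omega}T^{p_j}$, the map $t\mapsto x*w(t)$ works for $x*y$.
For $\eta\in\supp(p)$, the map $\dot e_\eta\circ w$ works for $e^p_\eta(y\restriction\alpha^p_\eta)$, since $p$ forces that $\dot e_\eta$ is monotone and extends $e^p_\eta$.
Both compositions belong to $W(p_j)$ for a large enough $j$.
\end{proof}

By the claim and \eqref{differ}, $(p,d_\omega)$ forces that $\dot b\restriction\delta\notin T^p_\delta$. But it also forces that $\dot T_\delta=T^p_\delta$. This is a contradiction.
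\end{proof}

\begin{thm}\label{getfusion}
Suppose, in addition, that $\add(\kappa,1)$ forces the tree property at $\kappa$.
Then some ${<}\kappa$-distributive $\kappa^+$-cc poset forces that there is a $\Gamma$-fusion tree.
\end{thm}
\begin{proof}
By Corollary~\ref{basic}, the iteration does not change $H_\kappa$, and every subset of $H_\kappa$ in the final extension appears at some stage $\xi<\kappa^+$.
Also, for each $\xi<\kappa^+$, there are up to equivalence only $2^\kappa=\kappa^+$ many $\mathbb P_\xi$-names for subsets of $H_\kappa$.
A strategy is coded by such a subset. So, by the usual bookkeeping, we may choose the names $(\dot r_\eta,\dot\sigma_\eta)$ in such a way that every strategy of the final extension is used at some stage.

Let $G$ be $\mathbb P_{\kappa^+}$-generic, write $G_\xi:=G\cap\mathbb P_\xi$, and let $T:=\dot T^G$.
In $V[G]$, Clause~\ref{F1} holds by Corollary~\ref{basic}(4), Clause~\ref{F3} holds by Lemma~\ref{rigid}, and $T$ is ${<}\kappa$-distributive by Corollary~\ref{basic}(1).

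Finally, let $d$ be a generic branch of $T$ over $V[G]$, and let $S$ be a $\kappa$-tree in $V[G][d]$, with a $T$-name $\dot S\in V[G]$.
The set $\{(u,s)\in T\times H_\kappa\mid u\Vdash\check s\in\dot S\}$ belongs to $V[G_\xi]$ for some nonzero $\xi<\kappa^+$, and hence $S$ is a $\kappa$-tree in $V[G_\xi][d]$.
As $d$ is also generic over $V[G_\xi]$, Corollary~\ref{basic}(2) shows that $V[G_\xi][d]$ is an $\add(\kappa,1)$-extension of $V$.
So $S$ has a branch there. This verifies Clause~\ref{F2}.
\end{proof}

\section{One tree away from the tree property}\label{basis}

Until the proof of the main theorem, $T\s{}^{<\kappa}m$ is a fixed $\Gamma$-fusion tree, and $\Vdash$ refers to forcing with $T$.

\begin{lemma}\label{aronszajn}
$T$ is a $\kappa$-Aronszajn tree, and it has an antichain of size $\kappa$.
\end{lemma}
\begin{proof}
Suppose that $b$ is a branch of $T$. By Clause~\ref{F3}, there are a node $t$ and a tame map $w$ such that $t\Vdash\check b=\hat w(\dot d)$.
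By extending $t$, we may assume that $\langle w(t\conc{i})\mid i<m\rangle$ is a fan.
Its nodes are pairwise incomparable, yet all of them are initial segments of $b$. This is a contradiction.

Next, set $\sigma(\alpha,u):=\langle u\conc{0,i}\mid i<m\rangle$, and let $e:T\rightarrow T$ follow $(\emptyset,\sigma)$.
If $s\subsetneq t$, then $e(s)\conc{0}\s e(t)$. If $s$ and $t$ are incomparable, then so are $e(s)$ and $e(t)$.
Therefore $\{e(t)\conc{1}\mid t\in T\}$ is an antichain of size $\kappa$.
\end{proof}

We say that a map $\pi$ from $T$ into a tree \emph{separates} a fan $\langle u_i\mid i<m\rangle$ iff the nodes $\pi(u_i)$, $i<m$, are pairwise incomparable.

\begin{lemma}\label{reading}
For every $\kappa$-Aronszajn tree $S$, there is a monotone map $\pi:T\rightarrow S$ such that, for every $u\in T$, $\pi$ separates some fan over $u$.
\end{lemma}
\begin{proof}
By Clause~\ref{F2}, fix a $T$-name $\dot b$ for a branch of $S$.
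Let $\pi(u)$ be the longest sequence $s$ with $\dom(s)\le\dom(u)$ such that $u\Vdash\check s\s\dot b$.
Then $\pi:T\rightarrow S$ is monotone, and every node has extensions with arbitrarily long images.
As $S$ has no branch, every node also has two extensions with incomparable images.

It follows that any two nodes $u,u'$ have extensions $v\supseteq u$ and $v'\supseteq u'$ with incomparable images.
Indeed, pick $v_0,v_1\supseteq u$ with incomparable images, and then $v'\supseteq u'$ whose image is longer than both.
Then $\pi(v')$ is incomparable with one of $\pi(v_0)$ and $\pi(v_1)$.
Now, given $u\in T$, start with the fan $\langle u\conc{i}\mid i<m\rangle$ and apply this observation to each pair of its coordinates in turn.
\end{proof}

\begin{thm}\label{primetree}
$T$ club-embeds into every $\kappa$-Aronszajn tree.
\end{thm}
\begin{proof}
Given a $\kappa$-Aronszajn tree $S$, take $\pi$ as in Lemma~\ref{reading}.
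Let $\sigma(\alpha,u)$ be a fan over $u$ that $\pi$ separates, let $e:T\rightarrow T$ follow $(\emptyset,\sigma)$, and set $f:=\pi\circ e$.
Then $f$ is monotone, and for every $t\in T$ the nodes $f(t\conc{i})$, $i<m$, are pairwise incomparable.
In particular, they properly extend $f(t)$, so that $\dom(f(t))\ge\dom(t)$ for all $t$.

Consider the club $D:=\{\delta\in\acc(\kappa)\mid f[T\restriction\delta]\s S\restriction\delta\}$.
The map $t\mapsto f(t)\restriction\dom(t)$ on $\bigcup_{\delta\in D}T_\delta$ is monotone and level-preserving.
Suppose that $s,t$ are incomparable nodes in its domain, and write $\beta:=\Delta(s,t)+1$.
Then $f(s\restriction\beta)$ and $f(t\restriction\beta)$ are incomparable, and both have height less than $\min\{\dom(s),\dom(t)\}$.
So the images of $s$ and $t$ are incomparable.
\end{proof}

We turn to lines. The group $\Gamma$ acts on the set of all linear orderings of $m$, where $i\mathrel{\lhd^g}j$ iff $g(i)\lhd g(j)$.
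As finite linear orders are rigid, there are exactly $m!/|\Gamma|$ many orbits.
Fix an antichain $A\s T$ of size $\kappa$, and for each linear ordering $\lhd$ of $m$, let
$$L_\lhd:=(A,<_\lhd).$$
By Lemmas \ref{treetoline} and \ref{aronszajn}, each $L_\lhd$ is a $\kappa$-Aronszajn line.

\begin{thm}\label{lines}
Suppose that $\mathcal R$ consists of one ordering from each orbit.
Then $\{L_\lhd\mid{\lhd}\in\mathcal R\}$ is a basis for the $\kappa$-Aronszajn lines, and every basis has at least $|\mathcal R|=m!/|\Gamma|$ many elements.
\end{thm}
\begin{proof}
We prove two claims.

\begin{claim}\label{embeds}
For every $\kappa$-Aronszajn line $K$, there is a ${\lhd}\in\mathcal R$ such that $L_\lhd$ embeds into $K$.
\end{claim}
\begin{proof}
Take $S$ and $x:S\rightarrow K$ as in Lemma~\ref{linetotree}, and then $\pi:T\rightarrow S$ as in Lemma~\ref{reading}.
Say that a fan $\langle u_i\mid i<m\rangle$ has \emph{type} $\lhd$ iff $\pi$ separates it and $\pi(u_i)\lex\pi(u_j)$ whenever $i\lhd j$.
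In this case, for every $g\in\Gamma$, the sequence $\langle u_{g(i)}\mid i<m\rangle$ is a fan of type $\lhd^g$ over the same nodes.
So $T$ is covered by the sets
$$U_\lhd:=\{u\in T\mid\text{there is a fan of type }{\lhd}\text{ over }u\},\qquad{\lhd}\in\mathcal R.$$
These finitely many sets are closed under initial segments, so their complements are open in $T$, and they cannot all be dense.
Thus, we may fix ${\lhd}\in\mathcal R$ and $r\in T$ such that every extension of $r$ is in $U_\lhd$.

Choose a strategy $(r,\sigma)$ such that $\sigma(\alpha,u)$ has type $\lhd$ whenever $r\s u$, and let $e:T\rightarrow T$ follow it.
Suppose that $a<_\lhd a'$ are in $A$. Write $\alpha:=\Delta(a,a')$ and $\langle u_i\mid i<m\rangle:=\sigma(\alpha,e(a\restriction\alpha))$.
This fan has type $\lhd$, and we have
$$a(\alpha)\lhd a'(\alpha),\qquad u_{a(\alpha)}\s e(a),\qquad u_{a'(\alpha)}\s e(a').$$
Hence $\pi(e(a))$ and $\pi(e(a'))$ are incomparable, and $\pi(e(a))\lex\pi(e(a'))$.
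So $x\circ\pi\circ e$ embeds $L_\lhd$ into $K$.
\end{proof}

\begin{claim}\label{far}
If $L_\lhd$ embeds into $L_\prec$, then $\lhd$ and $\prec$ lie in the same orbit.
\end{claim}
\begin{proof}
Let $h:L_\lhd\rightarrow L_\prec$ be an embedding. Let $R$ be the tree of all sequences
$$\langle(a(\beta),h(a)(\beta))\mid\beta<\alpha\rangle,$$
where $a\in A$ and $\alpha\le\min\{\dom(a),\dom(h(a))\}$.
As $h$ is injective and $T$ is a $\kappa$-tree, $R$ is a $\kappa$-tree.
By Clause~\ref{F2}, forcing with $T$ adds a branch to $R$, and its two coordinates are branches of $T$.
So, by Clause~\ref{F3}, there are a node $t$ and tame maps $w,w'$ such that
$$t\Vdash\forall\alpha<\kappa\,\exists a\in A\,\big(\hat w(\dot d)\restriction\alpha\s a\ \&\ \hat{w'}(\dot d)\restriction\alpha\s h(a)\big).$$
By extending $t$ and using tameness, we may assume that there are nodes $v,v'$ and $g,g'\in\Gamma$ such that for all $i<m$,
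$$v\conc{g(i)}\s w(t\conc{i})\quad\text{and}\quad v'\conc{g'(i)}\s w'(t\conc{i}).$$
For each $i<m$, the condition $t\conc{i}$ forces that $w(t\conc{i})\s\hat w(\dot d)$ and $w'(t\conc{i})\s\hat{w'}(\dot d)$.
So there is an $a_i\in A$ with $v\conc{g(i)}\s a_i$ and $v'\conc{g'(i)}\s h(a_i)$.
For all $i,j<m$, we get
$$g(i)\lhd g(j)\iff a_i<_\lhd a_j\iff h(a_i)<_\prec h(a_j)\iff g'(i)\prec g'(j).$$
That is, $\lhd^g$ and $\prec^{g'}$ coincide.
\end{proof}

By Claim~\ref{embeds}, our family is a basis.
Suppose that a $\kappa$-Aronszajn line $K$ embeds into both $L_\lhd$ and $L_\prec$, where ${\lhd},{\prec}\in\mathcal R$.
By Claim~\ref{embeds}, there is a ${\sqsubset}\in\mathcal R$ such that $L_\sqsubset$ embeds into $K$.
By Claim~\ref{far}, $\lhd$ and $\prec$ both coincide with $\sqsubset$.
So any basis needs a separate element for each member of $\mathcal R$.
\end{proof}

\begin{thm}\label{trivial}
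If $\kappa$ is strongly inaccessible, then $\chi(\kappa)=1$.
\end{thm}
\begin{proof}
By Lemma~\ref{aronszajn}, $\kappa$ is not weakly compact. Let $\langle C_\beta\mid\beta<\kappa\rangle$ be a $C$-sequence.
By Clause~\ref{F2}, $T$ forces that $\kappa$ is weakly compact, so we may fix a $T$-name $\dot C$ for a club as in Fact~\ref{todfact}.
For each $(\alpha,u)\in\kappa\times T$, pick a node $v\supseteq u$ and an ordinal $\gamma(\alpha,u)>\alpha$ such that $v\Vdash\gamma(\alpha,u)\in\dot C$,
and set $\sigma(\alpha,u):=\langle v\conc{i}\mid i<m\rangle$.
Let $e:T\rightarrow T$ follow $(\emptyset,\sigma)$, and consider the club
$$D:=\{\delta\in\acc(\kappa)\mid\forall t\in T\restriction\delta\,(\gamma(\dom(t),e(t))<\delta)\}.$$

Given $\alpha<\kappa$, pick $t\in T_\alpha$.
For all $\delta\in D\cap\alpha$ and $\varepsilon<\delta$, the ordinal $\gamma(\varepsilon,e(t\restriction\varepsilon))$ lies between $\varepsilon$ and $\delta$, and $e(t)$ forces it into $\dot C$.
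As $\dot C$ is forced to be closed, $e(t)\Vdash D\cap\alpha\s\dot C$.
Some extension of $e(t)$ forces $\dot C\cap\alpha=C_\beta\cap\alpha$ for a specific $\beta<\kappa$, and then $D\cap\alpha\s C_\beta$.
\end{proof}

\begin{remark}
In \cite{RYY}, triviality of $C$-sequences is obtained by pulling a club back from a $\kappa$-cc extension.
Here, Clause~\ref{F1} takes the place of the chain condition, and the criterion of \cite[\S2.3]{RYY} does not apply.
Indeed, if a $\kappa$-cc poset added a branch to $T$, then the nodes that may lie on this branch would form a $\kappa$-Aronszajn tree with no antichain of size $\kappa$.
This is impossible by Lemma~\ref{aronszajn} and Theorem~\ref{primetree}.
\end{remark}

\begin{proof}[Proof of the Main Theorem]
We first arrange the cardinal arithmetic of Section~\ref{forcing}.
Forcing with $\add(\kappa,1)$ yields $\kappa^{<\kappa}=\kappa$. It preserves the hypothesis, because $\add(\kappa,1)$ is forcing equivalent to its square.
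Forcing next with $\add(\kappa^+,1)$ yields $2^\kappa=\kappa^+$. It preserves the hypothesis too, because by now the latter is a statement about $H_{\kappa^+}$, which is unchanged.

If $n=1$, let $m:=2$ and let $\Gamma$ consist of both permutations of $m$.
Otherwise, let $m:=n$ and let $\Gamma$ consist of all permutations of $m$ that fix $0$.
In either case, $m!/|\Gamma|=n$. Use Theorem~\ref{getfusion} to add a $\Gamma$-fusion tree.
None of the three steps adds sequences of length less than $\kappa$.

Clauses (1) and (2) now follow from Lemma~\ref{aronszajn} and Theorems \ref{lines} and \ref{primetree}.
Suppose that $\kappa$ is strongly inaccessible. Then $\chi(\kappa)=1$ by Theorem~\ref{trivial}.
A linear order of size $\kappa$ that contains neither $\kappa$ nor $\kappa^*$ is a $\kappa$-Aronszajn line.
So adding $\kappa$ and $\kappa^*$ to the basis of Clause~(1) gives a basis of size $n+2$ for all linear orders of size $\kappa$.
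Conversely, any basis for the latter class must contain copies of $\kappa$ and $\kappa^*$, along with a basis for the $\kappa$-Aronszajn lines.
\end{proof}

The following instances of our hypothesis are collected in \cite[\S5]{HRY}.

\begin{fact}\label{instances}
In each of the following cases, it is consistent that $\add(\kappa,1)$ forces the tree property at $\kappa$:
\begin{enumerate}[label=(\arabic*)]
\item $\kappa$ is strongly inaccessible, relative to a weakly compact cardinal \cite[\S3]{Kunen};
\item $\kappa=\mu^{++}$ for a prescribed infinite cardinal $\mu=\mu^{<\mu}$, relative to a weakly compact cardinal above $\mu$ \cite[Lemma~4.14]{LHL};
\item $\kappa$ is the successor of a singular cardinal, relative to infinitely many supercompact cardinals \cite{Laver,MS}.
\end{enumerate}
\end{fact}

So the conclusion of the main theorem is consistent in all three cases, for every positive integer $n$.

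\begin{cor}
The following are equiconsistent:
\begin{enumerate}[label=(\arabic*)]
\item there is a weakly compact cardinal;
\item there is an $\aleph_2$-Aronszajn line that embeds into every $\aleph_2$-Aronszajn line;
\item for some strongly inaccessible $\kappa$, the least size of a basis for the linear orders of size $\kappa$ is three.
\end{enumerate}
\end{cor}
\begin{proof}
Starting from (1), we obtain (2) and (3) from Fact~\ref{instances} and the main theorem with $n:=1$.

Conversely, each of (2) and (3) provides a regular $\kappa\ge\aleph_2$ and a $\kappa$-Aronszajn line that embeds into all $\kappa$-Aronszajn lines.
By Proposition~\ref{coherent}, there is no coherent $\kappa$-Aronszajn tree.
By a theorem of K\"onig \cite[Theorem~3.9]{Konig}, $\square(\kappa)$ yields such a tree, so $\square(\kappa)$ fails.
By \cite[\S1]{Tod}, this implies that $\kappa$ is weakly compact in $L$.
\end{proof}

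\begin{remark}
The Proper Forcing Axiom implies the tree property at $\aleph_2$, and it is preserved by $\add(\aleph_2,1)$ \cite{KY}.
So the main theorem applies to $\kappa=\aleph_2$ over any model of this axiom.
As no subsets of $\omega_1$ are added, Moore's five-element basis survives, and we get finite nonempty bases for the Aronszajn lines at $\aleph_1$ and at $\aleph_2$ simultaneously.

Note also that $2^{\aleph_1}=\aleph_2<2^{\aleph_2}$ in our models for $\kappa=\aleph_2$.
One cardinal lower, Abraham and Shelah \cite{AS} proved that if $2^{\aleph_0}<2^{\aleph_1}$, then no $\aleph_1$-Aronszajn tree club-embeds into all the others.
Clause~(2) of the main theorem shows that their result does not lift to $\aleph_2$.
\end{remark}

\end{document}
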